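\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=(\alph*)}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[maintheorem]{Question}

\newcommand*{\RR}{\mathbb{R}}
\newcommand*{\QQ}{\mathbb{Q}}
\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\sF}{\mathscr{F}}
\newcommand*{\sH}{\mathscr{H}}
\newcommand*{\sO}{\mathscr{O}}
\newcommand*{\sP}{\mathscr{P}}
\newcommand*{\sQ}{\mathscr{Q}}
\newcommand*{\bt}{\mathbf{t}}
\newcommand*{\on}[1]{\langle #1\rangle}
\DeclareMathOperator{\Jac}{Jac}
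\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\trop}{trop}

\title{Higher Ceresa periods and treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ceresa rank of a curve $C$ is the dimension of the span of the cycles $[n]_*C$ in its Jacobian modulo algebraic equivalence. We show that the Ceresa rank of a tropical curve is at most the treewidth of its graph. Equality holds for very general edge lengths once each edge is replaced by a long enough chain of double edges. For very general curves on planar graphs, the two numbers agree up to a constant factor, and we determine all minor-closed classes with this property. The lower bounds come from Ceresa periods of every order, which also apply to algebraic curves in any characteristic.
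\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective curve of positive genus, embedded in its Jacobian. Colombo and van Geemen \cite{CvG} studied the $\QQ$-vector space spanned by the cycles $[n]_*X$, $n\in\ZZ$, modulo algebraic equivalence. We call its dimension $\rho(X)$ the \textit{Ceresa rank} of $X$. It equals $1$ exactly when the Ceresa cycle $X-[-1]_*X$ is torsion modulo algebraic equivalence. Ceresa \cite{Cer} proved that $\rho(X)\geq2$ for a very general complex curve of genus at least $3$, and it is shown in \cite{CvG} that $\rho(X)$ is less than the gonality. Lower bounds beyond $2$ concern cycles in the kernel of the Abel--Jacobi map. Fakhruddin \cite{Fak} obtained $\rho(X)\geq3$ for very general curves of genus at least $11$, and Voisin \cite{Voi14} showed that a very general complex plane curve of degree $d$ has $\rho(X)=d-2$.

Zharkov \cite{Zha} introduced algebraic equivalence for tropical cycles and found that Ceresa's theorem is already visible on the graph $K_4$. Ritter \cite{Rit} extended Zharkov's invariant to the Ceresa period of an arbitrary graph, and proved that it vanishes precisely for graphs of hyperelliptic type, that is, graphs with no $K_4$ or $L_3$ minor. These invariants, like those of \cite{CEL,CL,ACM}, are of Abel--Jacobi type, so they address only the step from rank $1$ to rank $2$.

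Here we ask which feature of a graph controls the whole Ceresa rank $\rho(C)$ of a tropical curve. Call $C$ \textit{generic} if its edge lengths are linearly independent over $\QQ$. For a simple graph $G$, let $G^{(m)}$ be obtained by replacing each edge with a path of $m$ double edges; for example, $L_3=K_3^{(1)}$. This operation preserves the treewidth $\tw(G)$.

\begin{maintheorem}\label{thm:A}
Every tropical curve $C$ with underlying graph $G$ satisfies $\rho(C)\leq\tw(G)$. If $G$ is simple and $m\geq\tw(G)$, then every generic tropical curve $C$ with underlying graph $G^{(m)}$ satisfies
\[
\rho(C)=\tw(G).
\]
\end{maintheorem}

\noindent Thus the treewidth of any graph is the dimension of a space of algebraic cycles. Without modifying the graph, we obtain the following forbidden minor statements. An \textit{apex graph} is one that becomes planar when a suitable vertex is removed.

\begin{maintheorem}\label{thm:B}
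Let $\sF$ be a minor-closed class of graphs, and let $C$ range over the generic tropical curves of positive genus whose underlying graph $G$ lies in $\sF$.
\begin{enumerate}
\item The rank $\rho(C)$ is bounded if and only if $\sF$ omits a planar graph.
\item If $\sF$ omits an apex graph, then there is a constant $c>0$ such that $c\tw(G)\leq\rho(C)\leq\tw(G)$. Otherwise, there are curves with $\rho(C)\leq3$ and $\tw(G)$ arbitrarily large.
\end{enumerate}
\end{maintheorem}

\noindent In particular, $\rho(C)$ and $\tw(G)$ agree up to a constant factor for planar graphs, and for graphs on any fixed surface.

Our lower bounds pass to algebraic curves with a given skeleton (Theorem~\ref{thm:skeleton}). On the algebraic side one may also delete edges, by normalizing nodes, and the restriction on the graph disappears.

\begin{maintheorem}\label{thm:C}
Let $S$ be an irreducible variety over an algebraically closed field of any characteristic. Consider a family of projective nodal curves over $S$ whose geometric generic fiber $X$ is smooth and connected of positive genus. Let $G$ be the dual graph of the fiber at a closed point $s$, and suppose that the locus along which all its nodes persist has codimension $\#E(G)$ at $s$. If $G$ has an $n\times n$ grid minor with $n\geq36k+25$, then $\rho(X)\geq k$. Consequently,
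\[
\rho(X)\geq c\,\tw(G)^{1/10}
\]
for an absolute constant $c>0$.
\end{maintheorem}

\noindent Treewidth is a known lower bound for gonality \cite{DG}; Theorem~\ref{thm:C} says that it also forces nontrivial algebraic cycles. For the very general complex curve this does not improve on \cite{Voi14}. Its point is that it applies to any family with a suitable degenerate member, in any characteristic. For recent criteria of reduction type concerning the step from rank $1$ to rank $2$, see \cite{SS}.

The main tool is a sequence of \textit{higher Ceresa periods} $\alpha_k(C)$. We define them through the tropical cycle class, with coefficients twisted by an exponential in the exterior algebra of $\RR$ over $\QQ$. This exponential plays the role of Mumford's differential forms on zero-cycles; compare \cite{ShSm}. The quotient in which the periods live is modeled on Voisin's infinitesimal invariant modulo algebraic equivalence \cite{Voi14}. Our two bounds follow the two sides of the Seymour--Thomas duality \cite{ST}: a tree decomposition produces an algebraic equivalence, and a haven produces a linear functional that detects $\alpha_k(C)$. The polynomials that we attach to vertex separators have the same shape as the separator-based derivations of graphic arrangements in \cite{Muh}.

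We do not determine $\rho(C)$ for every graph, nor do we address the question about arbitrary edge lengths raised in \cite{Rit}. The examples of small rank in Theorem~\ref{thm:B} have a vertex of large valence, which leaves the following open.

\begin{question}
For generic tropical curves on trivalent graphs, does $\rho(C)$ tend to infinity with the treewidth?
\end{question}

\subsection*{Outline}
Section~\ref{sec:background} fixes notation and states the results from graph theory that we use. Section~\ref{sec:upper} constructs the algebraic equivalences behind the upper bounds. In Section~\ref{sec:periods}, we define the higher periods and show that they bound the Ceresa rank of both tropical and algebraic curves from below. Section~\ref{sec:tools} proves that they are nonzero in the presence of a haven. The three theorems are deduced in Section~\ref{sec:proofs}.

\section{Background}\label{sec:background}

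\subsection{Graphs and treewidth}\label{sec:graphs}

The graph underlying a tropical curve is a finite connected multigraph with at least one edge. We subdivide loops, so that there are none, and orient each edge $e$ from $e^-$ to $e^+$. Treewidth and minors refer to the associated simple graph.

A \textit{tree decomposition} of $G$ is a tree whose nodes carry subsets of $V(G)$, called bags. The ends of each edge must lie in a common bag, and the bags containing a given vertex must form a nonempty subtree. The \textit{treewidth} $\tw(G)$ is the least $w$ for which all bags can be chosen of size at most $w+1$.

We say that $G$ \textit{contracts to} a simple graph $H$ if $V(G)$ is partitioned into connected parts indexed by $V(H)$, with two parts joined by an edge exactly when they are adjacent in $H$. A \textit{framed $n$-grid} is obtained from the square grid on $\{1,\ldots,n\}^2$ by adding any set of edges, each of which is a diagonal of a unit square or has both ends on the boundary. We use three known results.

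\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If $\tw(G)\geq k$, then one can assign to each set $U$ of at most $k$ vertices a component $\beta(U)$ of $G-U$, so that $U\subset U'$ implies $\beta(U')\subset\beta(U)$ \cite{ST}. Such a function is called a \textit{haven}.
\item\label{T2} There is a constant $c_1$ such that every graph of treewidth at least $c_1n^{10}$ has an $n\times n$ grid minor \cite{CT}. This is a quantitative form of the grid theorem of Robertson and Seymour.
\item\label{T3} For each apex graph $L$ there is a constant $c_L$ such that every connected graph with no $L$ minor and treewidth at least $c_Ln$ contracts to a framed $n$-grid, namely the triangulated grid $\Gamma_n$ of \cite{FGT}.
\end{enumerate}

\subsection{Tropical Jacobians}

Let $C$ be a tropical curve with underlying graph $G$, edge lengths $\ell_e$, and base vertex $v_0$. Put $N=H^1(G,\ZZ)$, and let $n_e\in N$ send a cycle $c\in H_1(G,\ZZ)$ to its coefficient $c_e$. The Jacobian \cite{MZ} is
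\[
J=\Jac(C)=N_\RR/\Lambda,\qquad \Lambda=\Bigl\{\sum_e c_e\ell_en_e : c\in H_1(G,\ZZ)\Bigr\}.
\]
The Abel--Jacobi map $\phi\colon C\to J$ sends $v_0$ to $0$ and has velocity $n_e$ along $e$. It induces an isomorphism on $H_1$.

A \textit{flow} with values in an abelian group $M$ is an element $\zeta=(\zeta_e)$ of $H_1(G,M)=\Hom(N,M)$, where $\zeta_e=\zeta(n_e)$. For instance, $e\mapsto n_e$ is a flow; this is the balancing condition.

\subsection{Tropical algebraic cycles}\label{sec:cycles}

All cycles have rational coefficients. A \textit{chain} in $J$ is a sum of symbols
\[
n\otimes(u,u'),\qquad n\in N_\QQ,\quad u,u'\in N_\RR,\quad u'-u\in\RR n.
\]
These symbols are linear in $n$, additive under subdivision of the oriented segment $(u,u')$, and invariant under translation by $\Lambda$. A segment of weight $m$, with primitive direction $n$ pointing from $u$ to $u'$, is the chain $mn\otimes(u,u')$. The group ring $\QQ[J]$ acts on chains by translation, and there is a $\QQ[J]$-linear boundary map
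\[
\partial\bigl(n\otimes(u,u')\bigr)=n\otimes([u']-[u])\in N_\QQ\otimes\QQ[J].
\]
Its kernel is the space $Z_1(J)$ of tropical $1$-cycles. Multiplication by $i\in\ZZ$ acts by $[i]_*(n\otimes(u,u'))=in\otimes(iu,iu')$.

Algebraic equivalence $\sim$ is generated by $W_t\sim W_{t'}$, where $W$ is a tropical $2$-cycle on the product of $J$ with a compact connected smooth tropical curve, and $W_t$ is its intersection with the fiber over a point $t$; see \cite{Zha} and \cite[Definition~5.1]{GS}. Translates of a cycle $Z$ are algebraically equivalent, because $\phi(C)$ generates $J$ and the cycles $Z+\phi(t)$ form a family. Hence $\QQ[J]$ acts on $Z_1(J)/{\sim}$ through its augmentation.

\subsection{Ceresa rank}\label{sec:rank}

We write $C$ also for the cycle $\phi_*C$. The \textit{Ceresa rank} $\rho(C)$ is the dimension of the span of the $[i]_*C$, $i\in\ZZ$, in $Z_1(J)/{\sim}$.

For an algebraic curve $X$ over an algebraically closed field, Beauville's decomposition \cite{Bea} gives $[i]_*X=\sum_{s\geq0}i^{s+2}X_{(s)}$ modulo algebraic equivalence, and $\rho(X)$ counts the nonzero $X_{(s)}$. Given $x_0\in X$, the modified diagonal on $X^m$ is $\Delta^m(X)=\sum_{I\neq\emptyset}(-1)^{m-\#I}\Delta_I$. Here $\Delta_I$ is the curve on which the coordinates in $I$ agree and the others equal $x_0$. For $m\geq3$, the conditions $\Delta^m(X)\sim0$, $X_{(m-2)}\sim0$, and $X_{(s)}\sim0$ for all $s\geq m-2$ are equivalent \cite{MY,Voi15}. Therefore
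\begin{equation}\label{eq:diagonal}
\rho(X)\leq m-2\iff\Delta^m(X)\sim0.
\end{equation}

\section{Upper bounds for the Ceresa rank}\label{sec:upper}

\subsection{Chains attached to polynomials}

Put $x_v=[\phi(v)]\in\QQ[J]$, and lift the image of each edge $e$ to a segment $(u_e,u_e')$ in $N_\RR$. For $K\subset E=E(G)$, let $\bd K$ be the set of vertices incident to both $K$ and $E\setminus K$. For $i\in\ZZ$ and $F=\sum_iF_iT^i\in\QQ[J][T^{\pm1}]$, define chains
\[
K_i=\sum_{e\in K}n_e\otimes(iu_e,iu_e'),\qquad F\on K=\sum_iF_i\,K_i.
\]

\begin{lemma}\label{lem:chains}\leavevmode
\begin{enumerate}
\item We have $\partial F\on K=\sum_{e\in K}n_e\otimes(F(x_{e^+})-F(x_{e^-}))$. Thus $F\on K$ is a cycle if $F(x_v)=0$ for all $v\in\bd K$.
\item If $(T-x_{e^-})(T-x_{e^+})$ divides $F$, then $F\on e=0$.
\item If $(T^a(T-1)^{r+1})\on E\sim0$ for all $a\in\ZZ$, then $\rho(C)\leq r$.
\end{enumerate}
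\end{lemma}

\begin{proof}
The formula in (a) is immediate. The terms at a vertex outside $\bd K$ cancel by balancing.

For (b), by $\QQ[J]$-linearity we may take $F=T^a(T-[u_e])(T-[u_e'])$ and compute in $N_\RR$. Every segment of $F\on e$ lies on the line $(a+2)u_e+\RR n_e$, and the boundary is zero by the formula in (a). A finite chain on a line with zero boundary vanishes.

In (c), the hypothesis says that the class of the cycle $E_i$ is a polynomial in $i$ of degree at most $r$. Its constant term is $E_0=0$, so these classes span a space of dimension at most $r$. Finally, $[i]_*C=iE_i$.
\end{proof}

\subsection{Treewidth}

\begin{proposition}\label{prop:tw}
For every tropical curve, $\rho(C)\leq\tw(G)$.
\end{proposition}

\begin{proof}
Let $w=\tw(G)$ and fix $a\in\ZZ$. Suppose that $K\subset E$ has $\#\bd K\leq w+1$. Choose a list $U$ of $w+1$ vertices, with repetitions allowed, that includes $\bd K$. Let $\mu(K)$ be the class modulo $\sim$ of the cycle
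\[
\Bigl(T^a\prod_{v\in U}(T-x_v)\Bigr)\on K.
\]
This class does not depend on $U$. Indeed, replacing a superfluous entry $v$ by $v'$ changes the cycle by $(x_v-x_{v'})F\on K$, where $F$ still vanishes on $\bd K$. This is a difference of two translates of a cycle.

Take a rooted tree decomposition with bags of size at most $w+1$, and assign each edge to a node whose bag contains its ends. Let $K(t)$ consist of the edges assigned to $t$ or its descendants. Any vertex of $\bd K(t)$ lies in the bags of both $t$ and its parent. Using a single list $U$ that includes the bag of $t$, we get
\[
\mu(K(t))=\sum_{t'\text{ child of }t}\mu(K(t'))+\sum_{e\text{ assigned to }t}\mu(e).
\]
The second sum vanishes by Lemma~\ref{lem:chains}(b). Induction from the leaves gives $\mu(E)=0$. Computing $\mu(E)$ with $U=(v_0,\ldots,v_0)$, we obtain the hypothesis of Lemma~\ref{lem:chains}(c).
\end{proof}

\subsection{Radius}

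\begin{proposition}\label{prop:radius}
If every vertex is joined to $v_0$ by a path of at most $r$ edges, then $\rho(C)\leq r+2$.
\end{proposition}

\begin{proof}
Take $m,n\in N_\QQ$ and $\ell\in\RR$, and put $x=[\ell m]$ and $y=[\ell n]$. The elements $m\otimes(x-1)$, $n\otimes(y-1)$, and $(m+n)\otimes(xy-1)$ are boundaries. Subtracting $y$ times the first and $x$ times the second from the third shows that $m\otimes(y-1)+n\otimes(x-1)$ is a boundary. Multiplying by $x-1$, we see that $n\otimes(x-1)^2$ is a boundary for every $n$.

Each $x_v$ is a product of at most $r$ such elements $x$. Hence $n\otimes(x_v-1)^{r+1}$ is a boundary. Choose chains $B_v(n)$ with this boundary, depending linearly on $n\in N_\QQ$. For $F\in\QQ[J][T^{\pm1}]$, the chain
\[
Z_e(F)=\bigl((T-1)^{r+1}F\bigr)\on e-F(x_{e^+})B_{e^+}(n_e)+F(x_{e^-})B_{e^-}(n_e)
\]
is a cycle that depends $\QQ[J]$-linearly on $F$. It vanishes for $F=T^a(T-x_{e^-})(T-x_{e^+})$, so it is algebraically trivial for $F=T^a(T-1)^2$. When we sum over $e$, the terms $B_v$ cancel by balancing. Thus $(T^a(T-1)^{r+3})\on E\sim0$, and Lemma~\ref{lem:chains}(c) applies.
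\end{proof}

\section{Higher Ceresa periods of a tropical curve}\label{sec:periods}

\subsection{Coefficient algebra}

Consider the exterior algebra over $\QQ$ of $\RR\oplus N_\QQ$, with its natural bigrading. We write $dt$ for the generator given by $t\in\RR$; thus $t\mapsto dt$ is $\QQ$-linear and injective. For $u=\sum t_in_i\in N_\RR$, put $du=\sum dt_i\,n_i$. This element is central and nilpotent. Define
\[
\sQ=\bigwedge\nolimits_\QQ(\RR\oplus N_\QQ)\big/(d\lambda:\lambda\in\Lambda),\qquad \epsilon(u)=\exp(du)\in\sQ.
\]
Then $du\in\sQ$ and $\epsilon(u)$ depend only on the image of $u$ in $J$, and $\epsilon(u+u')=\epsilon(u)\epsilon(u')$. For $n\in N_\QQ$ and $t\in\RR$, we have
\begin{equation}\label{eq:exp}
\epsilon(u+tn)-\epsilon(u)=dt\,\epsilon(u)n,\qquad \epsilon(u+tn)n=\epsilon(u)n.
\end{equation}

\subsection{Harmonic flows}

A flow $\zeta\in H_1(G,\sQ)$ determines an additive map
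\[
\hat\zeta\colon N_\RR\to\sQ,\qquad \sum t_in_i\mapsto\sum dt_i\,\zeta(n_i).
\]
We call $\zeta$ \textit{harmonic} if $\hat\zeta(\Lambda)=0$. Its \textit{potential} is then the function $\Phi=\hat\zeta\circ\phi$ on $V(G)$, which satisfies
\begin{equation}\label{eq:potential}
\Phi(v_0)=0,\qquad \Phi(e^+)-\Phi(e^-)=d\ell_e\,\zeta_e.
\end{equation}
Harmonic flows form a bigraded vector space $\sH$. Let $\sP\subset\sH$ be spanned by the flows $dt\,\zeta$ with $t\in\RR$ and $\zeta\in\sH$. Write $R_0\subset\RR$ for the $\QQ$-span of the edge lengths.

\begin{lemma}\label{lem:contract}\leavevmode
\begin{enumerate}
\item If $\zeta\in\sH$ and $ds\,\zeta=0$ for some $s\notin R_0$, then $\zeta\in\sP$.
\item If $q\in\sQ$ and $ds\,q=0$ for all $s\in\RR$, then $q=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $s\notin R_0$, choose a $\QQ$-linear form on $\RR$ that kills $R_0$ and takes the value $1$ at $s$. Contraction with it is an odd derivation $\iota$ that kills every $d\lambda$, so it acts on $\sQ$. It preserves $\sH$ because it anticommutes with each $d\ell_e$. In (a), we get $0=\iota(ds\,\zeta)=\zeta-ds\,\iota\zeta$. In (b), choose $s$ and the form so that the form also kills the finitely many real numbers occurring in a representative of $q$. Then $q=\iota(ds\,q)=0$.
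\end{proof}

\subsection{Period of a cycle}

Let $Z=\sum_\sigma n_\sigma\otimes(u_\sigma,u_\sigma')$ be a cycle. By \eqref{eq:exp}, the element $\epsilon(u)n_\sigma$ is constant along the segment $\sigma$. Since $Z$ is balanced, the singular chain $\sum_\sigma\epsilon(u_\sigma)n_\sigma\cdot\sigma$ is closed. We denote its class by
\[
\zeta(Z)\in H_1(J,\sQ)=H_1(G,\sQ).
\]
The component of bidegree $(0,1)$ is the usual tropical cycle class.

\begin{proposition}\label{prop:invariance}
The flow $\zeta(Z)$ is harmonic, and it lies in $\sP$ if $Z\sim0$.
\end{proposition}

\begin{proof}
A cycle $c\in H_1(G,\ZZ)$ is a linear function on $N_\RR$, so it defines a class in $H^1(J,\RR)$. Pair this class with $\zeta(Z)$ using the product $(t,q)\mapsto dt\,q$. Computed on $G$, the result is $\hat\zeta(Z)(\sum c_e\ell_en_e)$. Computed on $Z$, with $u_\sigma'-u_\sigma=t_\sigma n_\sigma$, it is
\[
\sum_\sigma c(n_\sigma)\,dt_\sigma\,\epsilon(u_\sigma)n_\sigma=\sum_\sigma c(n_\sigma)\bigl(\epsilon(u_\sigma')-\epsilon(u_\sigma)\bigr),
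\]
which vanishes by balancing. Thus $\zeta(Z)\in\sH$.

Now let $W$ be a family as in Section~\ref{sec:cycles}. Subdivide so that each cell of $W$ maps onto a vertex or an edge of the parameter curve. It suffices to compare the fibers at the ends of one edge $[0,l]$. The cells of dimensions $1$ and $2$ that map onto this edge are the vertices and edges of a finite graph $Y$. As $W$ has rational slopes,
\[
W_t=\sum_{\sigma\in E(Y)}n_\sigma\otimes(u_\sigma+tw_\sigma,\,u_\sigma'+tw_\sigma'),\qquad w_\sigma,w'_\sigma\in N_\QQ,
\]
where $(n_\sigma)$ is a flow on $Y$. The formula also holds at $t=0$ and $t=l$, since an endpoint is locally the divisor of a function with outgoing slope $1$ on this edge and slope $0$ on the others.

The resulting maps $g_t\colon Y\to J$ are homotopic. Hence $\zeta(W_t)$ is the image under $g_{0*}$ of the flow $\sigma\mapsto\epsilon(u_\sigma)(1+dt\,w_\sigma)n_\sigma$. It follows that $d(t-t')$ annihilates $\zeta(W_t)-\zeta(W_{t'})$. Choose $t\in[0,l]$ with $t\notin R_0$ and $l-t\notin R_0$. Two applications of Lemma~\ref{lem:contract}(a) give $\zeta(W_l)-\zeta(W_0)\in\sP$.
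\end{proof}

For $k\geq1$, define the \textit{$k$-th Ceresa period} $\alpha_k(C)\in\sH/\sP$ to be the class of the component of $\zeta(C)$ of bidegree $(k-1,k)$. This component and its potential are
\begin{equation}\label{eq:alpha}
\zeta^{(k)}_e=\frac{(d\phi(e^-))^{k-1}}{(k-1)!}\,n_e,\qquad \Phi^{(k)}(v)=\frac{(d\phi(v))^k}{k!},
\end{equation}
the latter by \eqref{eq:exp} and \eqref{eq:potential}.

\begin{corollary}\label{cor:rank}
The rank $\rho(C)$ is at least the number of $k$ for which $\alpha_k(C)\neq0$.
\end{corollary}

\begin{proof}
The class $\zeta([i]_*C)$ is the image under $[i]\circ\phi$ of the flow $e\mapsto\epsilon(i\phi(e^-))\,in_e$. Since $[i]$ acts on $H_1(J)$ as multiplication by $i$,
\begin{equation}\label{eq:eigen}
\zeta([i]_*C)=\sum_{k\geq1}i^{k+1}\zeta^{(k)}.
\end{equation}
As $i$ varies, the images of these elements in $\sH/\sP$ span the same space as the $\alpha_k(C)$, which have distinct bidegrees.
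\end{proof}

\subsection{Algebraic curves}

\begin{theorem}\label{thm:skeleton}
Let $K$ be an algebraically closed field that is complete for a nontrivial real valuation, and let $X$ be a smooth projective curve over $K$ with skeleton $C$. Then $\rho(X)$ is at least the number of $k$ for which $\alpha_k(C)\neq0$.
\end{theorem}

\begin{proof}
Extending $K$ cannot increase $\rho(X)$, so we may assume that the value group is $\RR$. We use the following facts from \cite{BR}. For a smooth projective curve $Y$ with skeleton $C_Y$, retraction of divisors induces a surjection $\trop\colon\Jac(Y)(K)\to\Jac(C_Y)$, and this is the tropicalization defined by Raynaud's uniformization. By functoriality of the uniformization, a homomorphism of Jacobians tropicalizes to a map induced by a homomorphism of the lattices $H^1(C_Y,\ZZ)$.

Call a homomorphism $\Jac(Y)(K)\to\sQ$ \textit{linear} if it is the composite of $\trop$ with a map of the form $\sum t_in_i\mapsto\sum dt_i\,\eta(n_i)$, where $\eta\in H_1(C_Y,\sQ)$. By Lemma~\ref{lem:contract}(b), $\eta$ is unique. Precomposition with a homomorphism of Jacobians preserves linearity. Put $A=\Jac(X)$, and extend $\epsilon\circ\trop$ additively to a map $\epsilon$ on zero-cycles of $A$.

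Let $f\colon Y\to A$ be a morphism. It tropicalizes to a map $h\colon C_Y\to J$ whose velocities $m_e\in N$ form a flow. By \eqref{eq:exp}, $\eta_e=\epsilon(h(e^-))m_e$ is a flow as well, and $d\ell_e\,\eta_e=\epsilon(h(e^+))-\epsilon(h(e^-))$ for each edge of any subdivision of $C_Y$. Summing along paths shows that $D\mapsto\epsilon(f_*D)$, on divisors of degree zero, factors through a linear homomorphism on $\Jac(Y)(K)$. In particular, it kills principal divisors, so $\epsilon$ is defined on $\CH_0(A)$.

It follows that for every $W\in\CH_1(Y\times A)$, the map $y\mapsto\epsilon(W_*y)$ on $\Jac(Y)(K)$ is linear. Indeed, for an irreducible curve $W$, either $W_*=0$ or $W_*=f_*g^*$, where $g$ and $f$ are the two projections from the normalization of $W$. For $Y=X$, this linear map is given by a harmonic flow, which we denote by $\eta(W)\in\sH$.

We claim that $\eta(W)\in\sP$ if $W$ is algebraically trivial. We may assume that $W=V_*y$, where $V\in\CH_2(Y\times X\times A)$ and $y\in\Jac(Y)(K)$. By additivity, we may also assume that $\trop(y)=sm$ with $m\in H^1(C_Y,\ZZ)$ and $s\notin R_0$, since such points generate $\Jac(Y)(K)$. For $x\in\Jac(X)(K)$, we have
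\[
\hat\eta(W)(\trop x)=\epsilon\bigl(V_*(y\times x)\bigr).
\]
For fixed $x$, the right side is a linear function of $y$, so it lies in $ds\,\sQ$. Thus $ds\,dt\,\eta(W)=0$ for all $t\in\RR$. Lemma~\ref{lem:contract} gives first $ds\,\eta(W)=0$ and then $\eta(W)\in\sP$.

Finally, choose $x_0\in X(K)$ retracting to $v_0$, let $j\colon X\to A$ be the Abel--Jacobi map, and let $\mathscr L$ be the normalized Poincar\'e bundle on $X\times A$. For $Z\in\CH_1(A)$, put $W_Z=c_1(\mathscr L)\cap(X\times Z)$. By the claim, $Z\mapsto\eta(W_Z)\bmod\sP$ factors through algebraic equivalence. For $x\in X(K)$, we have $[i]^*\mathscr L_x=\mathscr L_x^{\otimes i}$ and $j^*\mathscr L_x=\sO(x-x_0)$. Therefore
\[
(W_{[i]_*X})_*(x-x_0)=i\bigl([i\,j(x)]-[0]\bigr).
\]
The potential of $\eta(W_{[i]_*X})$ is thus $i(\epsilon(i\phi)-1)$ at every point of $C$. The flow \eqref{eq:eigen} has the same potential. Since $\phi(C)$ generates $J$, the two flows agree, and we conclude as in Corollary~\ref{cor:rank}.
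\end{proof}

\section{Computational tools}\label{sec:tools}

\subsection{Reduction to splines}

Let $H$ be a connected simple graph with a base vertex $v_0$. Define the graded commutative ring
\[
A=\QQ[y_f:f\in E(H)]\Big/\Bigl(y_f^2,\ \sum_fc_fy_f: f\in E(H),\ c\in H_1(H,\ZZ)\Bigr).
\]
Let $z_v\in A$ be the signed sum of the $y_f$ along a path from $v_0$ to $v$. A \textit{spline} is a function $\Phi\colon V(H)\to A$ with $\Phi(f^+)-\Phi(f^-)\in y_fA$ for each edge $f$. For example, $z^k\colon v\mapsto z_v^k$ is a spline of degree $k$. We call a spline \textit{negligible} if there is an edge $f$ such that all its values lie in $y_fA$ and $\Phi(f^+)=\Phi(f^-)$.

We say that $G$ \textit{contracts doubly} to $H$ if it contracts to $H$ with at least two edges between any two adjacent parts. The base vertex of $H$ is then the part containing that of $G$.

\begin{lemma}\label{lem:splines}
Suppose that $C$ is generic and $G$ contracts doubly to $H$. If $\alpha_k(C)=0$, then $z^k$ is a sum of negligible splines of degree $k$.
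\end{lemma}

\begin{proof}
For $f\in E(H)$, orient the edges $e$ of $G$ above $f$ in the same direction as $f$, and choose nonzero rational numbers $w_e$ for them with sum zero. Since the parts are connected, $\sum w_ee$ can be completed to a cycle $\omega_f\in H_1(G,\QQ)$ using only edges inside parts.

Introduce odd variables $a_f,b_f$. Send $n\in N_\QQ$ to $\sum_fn(\omega_f)b_f$. As $C$ is generic, we may choose a $\QQ$-linear map $\tau\colon\RR\to\bigoplus_f\QQ a_f$ with $\tau(\ell_e)=w_e^{-1}a_f$ if $e$ lies above $f$, and $\tau(\ell_e)=0$ if $e$ lies inside a part. Then $d\ell_e\,n_e$ maps to $y_f=a_fb_f$ in the first case and to $0$ in the second. We obtain an algebra map
\[
\sQ\to\bigwedge(a_f,b_f)\Big/\Bigl(\sum_fc_fy_f:c\in H_1(H,\ZZ)\Bigr).
\]
Grade the target by $\ZZ^{E(H)}$, giving $a_f$ weight $f$ and $b_f$ weight $-f$. Its weight zero part is $A$. Let $p\colon\sQ\to A$ be the algebra map followed by projection to weight zero. A monomial of weight zero that contains $a_f$ also contains $b_f$. Hence $p(d\ell_e\,\sQ)\subset y_fA$ if $e$ lies above $f$, while $p(dt\,\sQ)=0$ if $\tau(t)=0$. By \eqref{eq:potential}, $p$ turns the potential of any harmonic flow into a function that is constant on parts and is a spline on $H$. It turns $\Phi^{(k)}$ into $z^k/k!$.

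Every real number is a rational combination of lengths of edges between parts, plus an element of $\ker\tau$. So if $\alpha_k(C)=0$, then $z^k$ is a sum of splines $p(d\ell_e\,\Phi)$, where $\Phi$ is the potential of a harmonic flow and $e$ lies above an edge $f$. Such a spline has values in $y_fA$. It takes equal values at the ends of $f$, because $(d\ell_e)^2=0$. Taking components of degree $k$ finishes the proof.
\end{proof}

To apply the lemma, we need a functional that kills negligible splines but not $z^k$. For $P\subset V(H)$, let $\delta P$ be the set of edges with exactly one end in $P$. Let $D_P$ be the derivation of $\QQ[y_f]$ given by
\[
D_P\,y_f=1_P(f^+)-1_P(f^-).
\]
It kills the linear relations of $A$ and satisfies
\begin{equation}\label{eq:derivative}
D_P\,z_v=1_P(v)-1_P(v_0).
\end{equation}

\subsection{Subdivided graphs}

\begin{proposition}\label{prop:exact}
Let $G$ be simple, and let $C$ be a generic tropical curve with underlying graph $G^{(m)}$, based at a vertex of $G$. Then $\alpha_k(C)\neq0$ for $1\leq k\leq\min(m,\tw(G))$.
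\end{proposition}

\begin{proof}
The graph $G^{(m)}$ contracts doubly to the graph $H$ obtained by replacing each edge of $G$ with a path of $m$ edges. Number the edges of each path from $1$ to $m$. For $i\leq k$ and $t\in V(G)$, let $P_i(t)$ be the component containing $t$ after the $i$-th edge of every path is removed. It contains no other vertex of $G$.

For $\bt=(t_1,\ldots,t_k)\in V(G)^k$, put $D_\bt=D_{P_1(t_1)}\cdots D_{P_k(t_k)}$. The sets $\delta P_i(t_i)$ are pairwise disjoint, so $D_\bt$ kills the multiples of $y_f^2$ of degree $k$. It therefore defines a linear form on the degree $k$ part of $A$. This form kills the multiples of $y_f$ unless $f$ lies in some $\delta P_i(t_i)$.

Take a haven $\beta$ on $G$ as in \ref{T1}, and choose vertices $r(\bt)\in\beta(\{t_1,\ldots,t_k\})$. For a spline $\Phi$ of degree $k$, set
\[
\Theta(\Phi)=\sum_{\bt\in V(G)^k}D_\bt\,\Phi(r(\bt)).
\]
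Since $r(\bt)\neq t_i$, equation \eqref{eq:derivative} shows that only $\bt=(v_0,\ldots,v_0)$ contributes to $\Theta(z^k)$. Thus $\Theta(z^k)=(-1)^kk!$.

Suppose that $\Phi$ is negligible at an edge $f$, the $i$-th edge of the path joining $a,b\in V(G)$. If $i>k$, every term of $\Theta(\Phi)$ vanishes. Otherwise, fix the $t_j$ with $j\neq i$ and let $U$ be the set of these vertices. Only the choices $t_i=a$ and $t_i=b$ can contribute; call these tuples $\bt^a$ and $\bt^b$. Since all values of $\Phi$ are multiples of $y_f$, we have
\[
h(v):=D_{\bt^a}\Phi(v)=-D_{\bt^b}\Phi(v)\qquad\text{for all }v\in V(H).
\]
Let $f'$ be an edge of a path that replaces an edge of $G-U$. We claim that $h$ takes the same value at both ends of $f'$. If $f'=f$, this holds because $\Phi$ is negligible. If not, then $f'$ lies outside $\delta P_i(a)$ or outside $\delta P_i(b)$, because $G$ is simple. It also lies outside every $\delta P_j(t_j)$ with $j\neq i$. So one of $D_{\bt^a}$ and $D_{\bt^b}$ kills the multiples of $y_{f'}$, which proves the claim.

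Hence $h$ is constant on $\beta(U)$, which contains both $r(\bt^a)$ and $r(\bt^b)$. The two terms cancel, so $\Theta(\Phi)=0$. Lemma~\ref{lem:splines} now gives $\alpha_k(C)\neq0$.
\end{proof}

\subsection{Havens for sets of small content}

In a general graph, the disjoint cuts above cannot be fixed in advance, and we choose them one at a time. Define the \textit{content} of $U\subset V(H)$ by
\[
\kappa(U)=\min\sum_i(\diam B_i+1).
\]
The minimum runs over all families of nonempty vertex sets $B_i$ that cover $U$, and diameters are measured by counting edges in $H$. An \textit{$M$-haven} assigns a component $\beta(U)$ of $H-U$ to each $U$ with $\kappa(U)\leq M$, so that $U\subset U'$ implies $\beta(U')\subset\beta(U)$.

\begin{proposition}\label{prop:haven}
Suppose that $C$ is generic and $G$ contracts doubly to a graph $H$ that has a $(3k+2)$-haven. Then $\alpha_k(C)\neq0$.
\end{proposition}

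\begin{proof}
Put $M=3k+2$. For $U\subset V(H)$, let $A_U$ be the quotient of $A$ by the $y_f$ for which $f$ has both ends in $U$. A \textit{$U$-spline} is a function $V(H)\setminus U\to A_U$ that satisfies the spline condition on the edges of $H-U$. If $U\subset U'$, a $U$-spline determines a $U'$-spline, which we denote by the same letter.

The \textit{blocks} of $U$ are the components of the subgraph induced on $U$, together with the single vertices outside $U$. They partition $V(H)$. For a block $P$, let $U^P$ be the union of $U$, $P$, and the neighbors of $P$. Then
\begin{equation}\label{eq:content}
\kappa(U^P)\leq\kappa(U)+3.
\end{equation}
Indeed, merging two sets $B_i$ that meet or are adjacent does not increase the sum defining $\kappa$. So there is an optimal cover in which each component of $U$ lies in a single $B_i$. Adding its neighbors to that set costs at most $2$, and a vertex outside $U$ together with its neighbors costs at most $3$.

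The derivation $D_P$ induces a map $A_U\to A_{U^P}$. This is because it kills $y_f$ when $f$ has both ends in $U$, and because $y_f=0$ in $A_{U^P}$ when $f\in\delta P$. It sends $U$-splines to $U^P$-splines, since no edge of $H-U^P$ lies in $\delta P$.

Whenever $\kappa(U)+3r\leq M$, we define a linear form $\Theta_r^U$ on $U$-splines of degree $r$. A $U$-spline of degree $0$ is constant on each component of $H-U$, and $\Theta_0^U$ takes its value on $\beta(U)$. For $r\geq1$, inequality \eqref{eq:content} allows us to set
\[
\Theta_r^U(\Phi)=\sum_{P\text{ block of }U}\Theta_{r-1}^{U^P}(D_P\Phi).
\]
We claim that
\begin{equation}\label{eq:independent}
\Theta_r^U(\Phi)=\Theta_r^{U'}(\Phi)\qquad\text{if }U\subset U'\text{ and }\kappa(U')+3r\leq M.
\end{equation}
For $r=0$, this is the haven property. For $r\geq1$, each block $P'$ of $U'$ is a disjoint union of blocks $P$ of $U$. We have $D_{P'}=\sum_{P\subset P'}D_P$ and $U^P\subset(U')^{P'}$. By induction,
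\[
\sum_{P\subset P'}\Theta_{r-1}^{U^P}(D_P\Phi)=\sum_{P\subset P'}\Theta_{r-1}^{(U')^{P'}}(D_P\Phi)=\Theta_{r-1}^{(U')^{P'}}(D_{P'}\Phi).
\]
Summing over $P'$ proves \eqref{eq:independent}.

Let $\Theta=\Theta_k^\emptyset$. If $\Phi$ is negligible at $f$, then it becomes zero as a $U'$-spline for $U'=\{f^-,f^+\}$. As $\kappa(U')=2$, equation \eqref{eq:independent} gives $\Theta(\Phi)=0$. On the other hand, \eqref{eq:derivative} gives $D_Pz^r=-r\,1_P(v_0)\,z^{r-1}$ outside $U^P$. Exactly one block contains $v_0$, so $\Theta_r^U(z^r)=(-1)^rr!$ by induction. We conclude by Lemma~\ref{lem:splines}.
\end{proof}

\subsection{Grids}

\begin{proposition}\label{prop:grid}
Suppose that $C$ is generic and $G$ contracts to a framed $n$-grid. Then $\alpha_k(C)\neq0$ for every $k\geq1$ with $36k+25\leq n$.
\end{proposition}

\begin{proof}
Tile $\ZZ^2$ by the $4\times2$ bricks
\[
\{(x,y):\lfloor y/2\rfloor=j,\ \lfloor(x+2j)/4\rfloor=i\},\qquad i,j\in\ZZ.
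\]
Call a brick \textit{inner} if it lies in $\{2,\ldots,n-1\}^2$. Let $O$ be the set of grid points that are in no inner brick. It is connected, being a union of the boundary and of rectangles that meet the boundary. An inner brick touches six other bricks, even when diagonals are allowed, and is joined to each by two horizontal or two vertical edges. Hence $G$ contracts doubly to a graph $H$ whose vertices are $O$ and the inner bricks.

Put $M=3k+2$, so that $n>12M$. By Proposition~\ref{prop:haven}, it suffices to construct an $M$-haven on $H$. The bricks on a path of $r$ edges in $H-O$ occupy at most $4(r+1)$ consecutive rows and at most $4(r+1)$ consecutive columns. Every point of $O$ has a coordinate that is at most $4$ or at least $n-3$. It follows that any brick meeting the square
\[
Q=\{4M+1,\ldots,n-4M\}^2
\]
has distance at least $M$ from $O$ in $H$.

Consider $B\subset V(H)$ with $\diam B<M$. A shortest path between two members of $B$ that meet $Q$ avoids $O$. So the members of $B$ meet at most $4(\diam B+1)$ rows of $Q$, and at most that many columns. Therefore a set $U$ with $\kappa(U)\leq M$ meets at most $4M$ rows and $4M$ columns of $Q$. Since $Q$ has side $n-8M>4M$, some row and some column of $Q$ avoid $U$.

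The union of a row and a column is connected, and any two such unions intersect. Hence all those that avoid $U$ lie in a single component of $H-U$. Taking this component for $\beta(U)$ defines an $M$-haven.
\end{proof}

\section{Treewidth and forbidden minor characterizations}\label{sec:proofs}

\subsection{Tropical curves}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The upper bound is Proposition~\ref{prop:tw}. Subdividing and doubling edges preserve treewidth, so it also gives $\rho(C)\leq\tw(G)$ for curves on $G^{(m)}$. The reverse inequality follows from Proposition~\ref{prop:exact} and Corollary~\ref{cor:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Every planar graph is a minor of a grid. So if $\sF$ omits a planar graph, it has bounded treewidth by \ref{T2}, and $\rho(C)$ is bounded by Proposition~\ref{prop:tw}. Otherwise $\sF$ contains all grids, and $\rho(C)$ is unbounded by Proposition~\ref{prop:grid} and Corollary~\ref{cor:rank}. This proves (a).

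If $\sF$ omits an apex graph $L$, then \ref{T3}, Proposition~\ref{prop:grid}, and Corollary~\ref{cor:rank} give $\rho(C)\geq k$ whenever $\tw(G)\geq c_L(36k+25)$. Moreover, $\rho(C)\geq1$ because $C$ has nonzero cycle class. These two bounds give the constant $c$. If $\sF$ contains every apex graph, take a large grid together with one vertex joined to all the others. Its treewidth is large, while $\rho(C)\leq3$ by Proposition~\ref{prop:radius}.
\end{proof}

\subsection{Families of algebraic curves}

The last example shows that deleting edges can increase the Ceresa rank of a tropical curve. For algebraic curves, a standard specialization argument rules out the analogous behavior.

\begin{lemma}\label{lem:normalization}
Consider a projective nodal curve over a complete discrete valuation ring with algebraically closed residue field. Suppose that the geometric generic fiber $X$ is smooth, and that the special fiber $X_0$ is irreducible with normalization $X'$. Then $\rho(X')\leq\rho(X)$.
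\end{lemma}

\begin{proof}
We may assume that $X$ has positive genus. By \eqref{eq:diagonal}, we must show that $\Delta^m(X)\sim0$ implies $\Delta^m(X')\sim0$. After a finite base change, take the base point to be a section through the smooth locus. Write $\Delta^m(X)$ as a sum of differences $V_t-V_{t'}$, where $V$ is a cycle on $X^m\times Y$ and $t,t'$ are rational points of a smooth projective curve $Y$. We may assume that $Y$ has a regular model whose special fiber has smooth components.

Take the closure of $V$ over this model. Its refined Gysin pullbacks to the closed points of the model are algebraically equivalent cycles on $X_0^m$, because the special fiber is connected. At the reductions of $t$ and $t'$, they are the specializations of $V_t$ and $V_{t'}$ \cite[Section~20.3]{Ful}. Thus the image of $\Delta^m(X')$ in $X_0^m$ is algebraically trivial.

It remains to see that pushforward along $(X')^m\to X_0^m$ is injective modulo algebraic equivalence. For any smooth curve $Y'$, each subvariety of $X_0^m\times Y'$ is the birational image of a subvariety of $(X')^m\times Y'$, so algebraic equivalences lift. Two lifts of the same curve in $X_0^m$ differ only in coordinates that are constant on them, so they are algebraically equivalent.
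\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that $G$ has an $n\times n$ grid minor. Since $G$ is connected, we can enlarge the branch sets of the minor until they partition $V(G)$. Let $F$ consist of the loops of $G$ and the edges between branch sets that are not adjacent in the grid. Then $G\setminus F$ is connected and contracts to the grid.

Let $\sO$ be the quotient of the completed local ring of $S$ at $s$ by a minimal prime. The node $e$ has a local equation $xy=q_e$ with $q_e\in\sO$. By hypothesis, the $q_e$ are part of a system of parameters. Let $\mathfrak p$ be a minimal prime over $(q_e:e\in F)$, and put $\sO'=\sO/\mathfrak p$. Since $\dim\sO'\geq\dim\sO-\#F$, the remaining parameters form a system of parameters of $\sO'$. By Cohen's structure theorem, $\sO'$ is a finite extension of the power series ring in these parameters.

Over $\sO'$, the nodes in $F$ persist and the others are smoothed. Normalizing along the former gives a nodal curve with smooth connected geometric generic fiber $X'$, whose special fiber has dual graph $G\setminus F$. We have $\rho(X')\leq\rho(X)$. This is clear if $F$ is empty, and otherwise it follows from Lemma~\ref{lem:normalization}, applied to a discrete valuation ring that dominates $\sO_{\mathfrak p}$.

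Give the parameters of $\sO'$ positive real weights that are linearly independent over $\QQ$. Extend the resulting monomial valuation to a complete algebraically closed field over which $X'$ is defined. By integrality, this valuation is centered at the maximal ideal of $\sO'$. The skeleton of $X'$ is therefore a generic tropical curve with underlying graph $G\setminus F$, since the length of $e$ is the weight of $q_e$. If $n\geq36k+25$, then Proposition~\ref{prop:grid} and Theorem~\ref{thm:skeleton} give $\rho(X)\geq\rho(X')\geq k$.

The last assertion follows from \ref{T2} and the inequality $\rho(X)\geq1$.
\end{proof}

\end{document}
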